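\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cm}{\check{\mu}}
\newcommand{\crho}{\check{\rho}}
\newcommand{\dst}{d_{\mathrm{st}}}
\newcommand{\Ind}{\operatorname{Ind}}

\title{Quantum Langlands duality for $\W$-algebra modules at rational levels}
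\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feigin--Frenkel duality is expected to exchange the twisted quantum Hamiltonian reductions of Weyl modules for Langlands dual Lie algebras. Arakawa and Frenkel proved this at irrational levels. In this paper, we treat all non-critical rational levels, for every simple Lie algebra. We show that the duality holds at every positive rational level. At every negative rational level, it holds after one side is replaced by its contragredient, and this correction is in general necessary.
\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a finite-dimensional simple Lie algebra over $\C$ and $\check\g$ its Langlands dual. We denote by $\V^\kappa(\g)$ the affine vertex algebra, with the level shifted so that $\kappa=0$ is critical. Its quantum Hamiltonian reduction along the principal nilpotent orbit is the $\W$-algebra $\W^\kappa(\g)$. For $\kappa\neq0$, and with the normalisation of \S\ref{sec:Lie}, Feigin--Frenkel duality \cite{FF91,AFO18} is an isomorphism
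\[
\W^\kappa(\g)\simeq \W^{1/\kappa}(\check\g).
\]

The reduction functor can be twisted by a dominant coweight $\cm$. Applied to the Weyl module $\mathbb{V}^\kappa_\lambda$ of dominant integral highest weight $\lambda$, it gives a $\W^\kappa(\g)$-module
\[
T^\kappa_{\lambda,\cm}=\HH^0_{\cm}(\mathbb{V}^\kappa_\lambda).
\]
The same construction for $\check\g$, with the roles of $\lambda$ and $\cm$ exchanged, gives a module $\check T^{1/\kappa}_{\cm,\lambda}$. The isomorphisms
\begin{equation}\label{eq:conj}
T^\kappa_{\lambda,\cm}\simeq \check T^{1/\kappa}_{\cm,\lambda}
\end{equation}
were conjectured by Creutzig--Gaiotto \cite{CG20} and Gaitsgory \cite{Gai18}. They are a basic ingredient in the vertex-algebraic approaches to the quantum geometric Langlands program \cite{FG20,Gai18}.

Arakawa and Frenkel \cite{AF19} proved \eqref{eq:conj} for irrational $\kappa$, where both modules are irreducible. For rational $\kappa$ the two modules still have the same character, but they are usually reducible, and an example for $\mathfrak{sl}_2$ in \cite{AF19} shows that \eqref{eq:conj} can fail. To our knowledge, no general form of the duality has been established at rational levels. The recent results of \cite{CDN26} on Kazhdan--Lusztig categories of $\W$-algebras also assume an irrational level.

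\subsection*{Main results}
For a graded $\W^\kappa(\g)$-module $Z$, let $Z^\vee$ be its contragredient twisted by the diagram automorphism $-w_0$. This duality preserves highest weights. In the following statements, $\g$, $\lambda$, $\cm$ are arbitrary and $\kappa\neq0$.

\begin{theorem}\label{intro:main}
\leavevmode
\begin{enumerate}
\item If $\kappa\notin\Q_{<0}$, then $T^\kappa_{\lambda,\cm}\simeq \check T^{1/\kappa}_{\cm,\lambda}$.
\item If $\kappa\notin\Q_{>0}$, then $T^\kappa_{\lambda,\cm}\simeq (\check T^{1/\kappa}_{\cm,\lambda})^\vee$.
\end{enumerate}
\end{theorem}

At positive levels, we also obtain a free field realisation of these modules.

\begin{theorem}\label{intro:Fock}
If $\kappa\notin\Q_{<0}$ or $\lambda=0$, then $T^\kappa_{\lambda,\cm}$ embeds into the Fock module of highest weight $\lambda-\kappa\cm$.
\end{theorem}

Finally, the contragredient in Theorem \ref{intro:main} (2) cannot be removed.

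\begin{corollary}\label{intro:negative}
Let $\kappa\in\Q_{<0}$.
\begin{enumerate}
\item The module $T^\kappa_{\lambda,0}$ is generated by its highest weight vector. It satisfies \eqref{eq:conj} if and only if it is irreducible.
\item Unless $\g$ is simply-laced and $\kappa=-1$, there is a pair $(\lambda,\cm)$ for which \eqref{eq:conj} fails.
\end{enumerate}
\end{corollary}

We do not treat the critical level. In the case excluded in Corollary \ref{intro:negative} (2), Theorem \ref{intro:main} applies, but we do not decide whether \eqref{eq:conj} holds as well.

Our starting point is the method of Fasquel and Nakatsuka \cite{FN25}. They identify two different reductions of a Weyl module by applying both to Wakimoto modules and matching the results through a change of free fields. The proof of \eqref{eq:conj} in \cite{AF19} is of the same kind. These arguments need a generic level, because they rely on the exactness of the Wakimoto resolution.

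We keep the comparison inside a common free field module, but we do not use a resolution. Instead, we let the level and the highest weight vary, so that the reductions become lattices in one generic Fock module. The map to the Wakimoto module determines these lattices in codimension one, and this determines them everywhere. The sign of $\kappa$ then enters through the single equation \eqref{eq:key}. Reduction to codimension one is a familiar device in deformed category $\mathcal{O}$, see \cite{AJS94,Fie06}.

\subsection*{Organisation of the paper}
In \S\ref{sec:prelim}, we set up the $\W$-algebras and the twisted reductions. In \S\ref{sec:Wak}, we compare induced modules with Wakimoto modules, before and after reduction. In \S\ref{sec:duality}, we state a duality for families of modules together with Theorem \ref{intro:main}, and both are proved in \S\ref{sec:proof}. Theorem \ref{intro:Fock} and Corollary \ref{intro:negative} are established in \S\ref{sec:free}.

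\section{Preliminary on $\W$-algebras}\label{sec:prelim}
\subsection{Simple Lie algebras}\label{sec:Lie}
Let $\g=\n\oplus\h\oplus\n^-$ be a triangular decomposition, and put $\bo=\h\oplus\n$ and $\bo^-=\h\oplus\n^-$. We write $\Delta\supset\Delta^+$ for the roots and the positive roots, $\alpha_1,\dots,\alpha_r$ for the simple roots, and $Q_+$ for the monoid they generate. Let $W$ be the Weyl group, $w_0$ its longest element, and $\rho$, $\crho$ the Weyl vector and covector.

We identify $\h$ with $\h^*$ by the invariant form $(\cdot,\cdot)$ for which long roots have square length $2$. Thus
\[
\alpha^\vee=\alpha/c_\alpha,\qquad c_\alpha=(\alpha,\alpha)/2\in\Q_{>0}.
\]
The Lie algebra $\check\g$ has Cartan subalgebra $\h$ and roots $\alpha^\vee$. We equip it with the invariant form extending the same form on $\h$. The arguments below allow any positive rational multiple of the normalised form, so they apply to $\check\g$ too.

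The vertex algebra $\V^\kappa(\g)$ is the one attached to $\kappa(\cdot,\cdot)$ minus half the Killing form. For a $\g$-module $E$, we denote by $\Ind E$ the $\V^\kappa(\g)$-module induced from $\g[t]$. It is graded by \emph{depth}, with $E$ in depth zero. In particular, $\mathbb{V}^\kappa_\lambda=\Ind L_\lambda$, where $L_\lambda$ is the simple $\g$-module of highest weight $\lambda$.

\subsection{$\W$-algebras}
Let $\pi^\kappa$ be the Heisenberg vertex algebra on $\h$ with form $\kappa(\cdot,\cdot)$. The Miura map embeds $\W^\kappa(\g)$ into $\pi^\kappa$. For $\Lambda\in\h^*$, let $F(\Lambda)=\bigoplus_{d\geq0}F(\Lambda)_d$ be the Fock module of highest weight $\Lambda-\rho+\kappa\crho$. Then $\dim F(\Lambda)_d=P(d)$, where
\[
\sum_d P(d)x^d=\prod_{n\geq1}(1-x^n)^{-r}.
\]
We use the following facts. They hold over $\C[\kappa^{\pm1}]$ and are compatible with specialisation of $\kappa$.
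\begin{itemize}
\item[(F1)] The algebra $\W^\kappa(\g)$ is freely generated by fields $W^1,\dots,W^r$. Their conformal weights $d_i$ are the degrees of basic invariants $I_i\in S(\h)^W$. In $\pi^\kappa$, the field $W^i$ equals $I_i$ plus terms of smaller degree in the Heisenberg fields \cite{FBZ04,Ara17}.
\item[(F2)] The isomorphism $h\mapsto-\kappa h$ from $\pi^\kappa$ to the Heisenberg algebra of $\check\g$ at level $1/\kappa$ identifies $\W^\kappa(\g)$ with $\W^{1/\kappa}(\check\g)$ and preserves the conformal vectors \cite{FF91,AFO18}. It identifies $F(\Lambda)$ with the Fock module $\check F(-\Lambda/\kappa)$ of $\check\g$.
\item[(F3)] The Zhu algebra of $\W^\kappa(\g)$ acts on $F(\Lambda)_0$ by a character which depends only on the $W$-orbit of $\Lambda$ \cite{Ara07,Ara17}. We call this character the \emph{highest weight}.
\end{itemize}

The automorphism $-w_0$ of $\pi^\kappa$ permutes the screening operators, so it preserves $\W^\kappa(\g)$. It also fixes the conformal vector. We use it to define $Z^\vee$ as in the introduction. The contragredient of $F(\Lambda)$ is $F(-\Lambda)$, hence
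\begin{equation}\label{eq:Fockdual}
F(\Lambda)^\vee\simeq F(w_0\Lambda).
\end{equation}

\subsection{Twisted reductions}
Fix a dominant coweight $\cm$ and set $\gamma=\cm+\crho$. The BRST complex of a $\V^\kappa(\g)$-module is its tensor product with the $bc$-systems $\varphi_\alpha,\varphi_\alpha^*$ ($\alpha\in\Delta^+$). The twisted differential is
\[
d=\dst+d_{\cm},\qquad d_{\cm}=\sum_{i}\int z^{(\alpha_i,\cm)}\varphi^*_{\alpha_i}(z)\,dz,
\]
where $\dst$ is the differential of semi-infinite cohomology for $\n(\!(t)\!)$. Through spectral flow, the cohomology $\HH^\bullet_{\cm}$ is a functor to $\W^\kappa(\g)$-modules \cite{AF19}.

Suppose that the module has highest weight $\nu$. We give a vector of depth $j$ and $\h$-weight $\nu-\eta$ the \emph{degree} $j+(\eta,\gamma)$. The differential preserves the degree. On cohomology, the degree is the conformal grading up to a constant.

For $E=L_\lambda$, the next lemma is due to \cite{AF19}, and we follow their argument.

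\begin{lemma}\label{lem:vanish}
Let $S$ be a commutative $\C[\kappa^{\pm1}]$-algebra. Let $E=\bigoplus_{\eta\in Q_+}E_{\nu-\eta}$ be a $\g$-module over $S$ whose weight spaces are free of finite rank. Then $\HH^i_{\cm}(\Ind E)=0$ for $i\neq0$. The module $\HH^0_{\cm}(\Ind E)$ commutes with base change, and its graded pieces are free, with generating series
\begin{equation}\label{eq:char}
\prod_{n\geq1}(1-x^n)^{-r}\prod_{\alpha\in\Delta^+}(1-x^{(\alpha,\gamma)})\sum_\eta \operatorname{rank}(E_{\nu-\eta})\,x^{(\eta,\gamma)}.
\end{equation}
\end{lemma}
\begin{proof}
For $a\in\g$, let $\widehat a(z)$ be the current $a(z)$ corrected by the usual ghost bilinear \cite[Chapter 15]{FBZ04}. Let $C_-(E)$ be the subspace generated from $E$ by the modes $\widehat a_{-n}$ ($a\in\bo^-$, $n\geq1$) and $\varphi^*_{\alpha,-n}$ ($n\geq0$). It is a subcomplex.

The full complex is the tensor product of $C_-(E)$ with the complex generated by $\varphi_{\alpha,-n}$ and $[d,\varphi_{\alpha,-n}]$ ($n\geq1$), whose cohomology is $\C$. So it suffices to consider
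\[
C_-(E)\simeq U(t^{-1}\bo^-[t^{-1}])\otimes\textstyle\bigwedge^\bullet(\n[t]^*)\otimes E,
\]
where $\n[t]^*$ is the restricted dual. Each graded piece has finite rank.

The operator $d_{\cm}$ does not act on $E$ and is defined over $\C$. Its leading term for the PBW filtration is the Koszul differential of a linear map $t^{-1}\bo^-[t^{-1}]\to\n[t]^*$. Up to sign, this map is the transpose of
\[
\operatorname{ad}\Big(\sum_i t^{(\alpha_i,\cm)}f_i\Big)\colon\n[t]\longrightarrow\bo[t],
\]
where $f_i\in\g_{-\alpha_i}$ are the simple root vectors. The last map is injective, because $\sum_i t^{(\alpha_i,\cm)}f_i$ is conjugate to $\sum_if_i$ by the loop $t^{\cm}$. Its transpose is thus surjective. Hence $(C_-(E),d_{\cm})$ is homotopy equivalent to a free module in cohomological degree zero.

Now $d_{\cm}$ lowers the height of the $\h$-weight by one, while $\dst$ preserves it. We choose the homotopy to raise the height by one. Its composition with $\dst$ is then nilpotent on each graded piece. By the homological perturbation lemma, $(C_-(E),d)$ is homotopy equivalent to the same free module. Formula \eqref{eq:char} is the Euler characteristic of $C_-(E)$.
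\end{proof}

In particular, $E\mapsto\HH^0_{\cm}(\Ind E)$ is exact on such modules. If $E$ is a Verma module or its dual, then \eqref{eq:char} equals $\sum_dP(d)x^d$.

\section{Wakimoto realisation}\label{sec:Wak}
Let $R=\C[\kappa^{\pm1}]\otimes\C[\h^*]$, and let $\nu$ be the universal weight. Denote by $M_\nu$ and $M_\nu^*$ the Verma and dual Verma $\g$-modules over $R$. Denote by $\WW$ the Wakimoto module over $R$ of highest weight $\nu$. It is the tensor product of the $\beta\gamma$-systems attached to $\Delta^+$ with a Fock module. We recall its properties from \cite{FF90,Fre07} and \cite[\S3]{AF19}.
\begin{itemize}
\item[(W1)] The module $\WW$ has the character of an affine Verma module, and its depth zero part is $M_\nu^*$.
\item[(W2)] Every specialisation of $\WW$ is cofree over $\n[t]$ and free over $t^{-1}\n[t^{-1}]$. The $\h$-weights of its $\n[t]$-invariants lie in $\nu+Q_+$. Those of its $t^{-1}\n[t^{-1}]$-coinvariants lie in $\nu-Q_+$.
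\item[(W3)] We have $\HH^i_{\cm}(\WW)\simeq\delta_{i,0}F(\nu+\rho-\kappa\gamma)$ as $\W^\kappa(\g)$-modules, and the class of the highest weight vector spans the top. Similarly, the cohomology for $\dst$ alone is the Fock module of highest weight $\nu$, in cohomological degree zero.
\end{itemize}

By (W1), we have homomorphisms between modules of equal character,
\[
\MM:=\Ind M_\nu\longrightarrow\II:=\Ind M_\nu^*\longrightarrow\WW.
\]
The next lemma is a local form of the determinant formulas of \cite{Fre92}.

\begin{lemma}\label{lem:affine}
Let $\p\subset R$ be a prime ideal of height one. The map $\MM_\p\to\WW_\p$ is injective. It is bijective unless $\p$ is generated by
\begin{equation}\label{eq:KK}
(\nu+\rho,\alpha)+j\kappa-mc_\alpha
\end{equation}
with $\alpha\in\Delta^+$, $m\geq1$ and $j\geq0$. In that case, its cokernel is the affine Verma module over the residue field with highest weight $\nu-m\alpha$, placed in depth $mj$.

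The same holds for $\II_\p\to\WW_\p$, with $j\geq1$ in place of $j\geq0$.
\end{lemma}
\begin{proof}
Let $\MM^*$ be the dual affine Verma module. There are maps $\MM\to\WW\to\MM^*$ whose composition is the Shapovalov map. All three modules become isomorphic over the fraction field of $R$, so these maps are injective. The same applies to $\MM\to\II\to\WW$.

By the Kac--Kazhdan formula \cite{KK79}, the Shapovalov determinants are, up to units, products of the elements \eqref{eq:KK}. Here $m\geq1$, and $\beta=\alpha+j\delta$ runs over all positive real affine roots, so $\alpha$ may be negative. These elements are pairwise non-associate. If $\p$ contains none of them, all the modules coincide at $\p$.

Suppose that $\p$ corresponds to $(\beta,m)$. Let $\mathbb{L}$ be the Verma module over the residue field whose highest weight is that of $\MM$ minus $m\beta$. At the generic point of the hyperplane, $\pm\beta$ are the only integral real roots, so $\mathbb{L}$ is irreducible.

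By the determinant formula, the graded length of $\MM^*_\p/\MM_\p$ is the character of $\mathbb{L}$. The radical of the fibre of $\MM$ contains $\mathbb{L}$, and its graded dimension is at most this length. Thus the radical is $\mathbb{L}$, and $\MM_\p^*/\MM_\p\simeq\mathbb{L}$. It follows that $\WW_\p$ is either $\MM_\p$ or $\MM^*_\p$.

Let $\alpha>0$. The fibre of $\MM$ has a singular vector of $\h$-weight $\nu-m\alpha\notin\nu+Q_+$. By (W2), we must have $\WW_\p=\MM_\p^*$.

Let $\alpha<0$. The fibre of $\MM^*$ surjects onto $\mathbb{L}$. Its $t^{-1}\n[t^{-1}]$-coinvariants therefore have the weight $\nu-m\alpha\notin\nu-Q_+$. By (W2), we must have $\WW_\p=\MM_\p$.

Finally, $M_\nu\to M_\nu^*$ is bijective at $\p$ if and only if $j\neq0$. So $\II_\p=\MM_\p$ for $j\neq0$. For $j=0$, we have $\II_\p\neq\MM_\p$, whence $\II_\p=\WW_\p$.
\end{proof}

We now apply the reduction. We use $\Lambda=\nu+\rho-\kappa\gamma$ as a coordinate on $\operatorname{Spec}R$, and write $F=F(\Lambda)$. Lemma \ref{lem:vanish} and (W3) give homomorphisms
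\[
X_{\cm}:=\HH^0_{\cm}(\MM)\longrightarrow Y_{\cm}:=\HH^0_{\cm}(\II)\longrightarrow F,
\]
which are bijective in degree zero. For $\alpha\in\Delta$ and integers $m,n$, set
\begin{equation}\label{eq:f}
f_{\alpha,m,n}=(\Lambda,\alpha)+n\kappa-mc_\alpha.
\end{equation}

\begin{proposition}\label{prop:reduced}
Let $\p\subset R$ be a prime ideal of height one. The map $(X_{\cm})_\p\to F_\p$ is injective. It is bijective unless $\p=(f_{\alpha,m,n})$ with $\alpha\in\Delta^+$, $m\geq1$ and $n\geq(\alpha,\gamma)$. In that case, its cokernel has length $P(d-mn)$ in degree $d$.

The same holds for $Y_{\cm}$, with $n>(\alpha,\gamma)$ in place of $n\geq(\alpha,\gamma)$.
\end{proposition}
\begin{proof}
The element \eqref{eq:KK} equals $f_{\alpha,m,n}$ with $n=j+(\alpha,\gamma)$. In the exceptional cases of Lemma \ref{lem:affine}, take the long exact sequence of
\[
0\to\MM_\p\to\WW_\p\to\mathbb{L}\to0,
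\]
or of its analogue for $\II$. By Lemma \ref{lem:vanish} and (W3), all terms have cohomology in degree zero only. So the map is injective with cokernel $\HH^0_{\cm}(\mathbb{L})$. This cokernel has the graded dimension of a Fock module, shifted by the degree $mj+m(\alpha,\gamma)=mn$ of the highest weight vector of $\mathbb{L}$.
\end{proof}

\section{Quantum Langlands duality}\label{sec:duality}
A \emph{family} is a graded $\W^\kappa(\g)$-module $Z=\bigoplus_{d\geq0}Z_d$ over $R$ such that each $Z_d$ is free of rank $P(d)$, and $Z_0$ has the same highest weight as $F_0$. The modules $F$, $X_{\cm}$ and $Y_{\cm}$ are families. By (F3) and \eqref{eq:Fockdual}, the dual $Z^\vee$ of a family is a family.

Let $\lambda$ be a dominant integral weight of $\g$, viewed as a coweight of $\check\g$. We apply \S\ref{sec:Wak} to $\check\g$ at level $1/\kappa$, with twist $\lambda$ and coordinate $\check\Lambda=-\Lambda/\kappa$. By (F2), this gives two more families, with maps
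\[
\check X_\lambda\longrightarrow\check Y_\lambda\longrightarrow F.
\]
The analogues of \eqref{eq:f} for $\check\g$ satisfy
\begin{equation}\label{eq:fdual}
\check f_{\alpha^\vee,n,m}=(\check\Lambda,\alpha^\vee)+\frac m\kappa-\frac n{c_\alpha}=-\frac{f_{\alpha,m,n}}{\kappa c_\alpha}.
\end{equation}

Fix $\kappa_0\in\C^\times$ and set $\Lambda_0=\lambda+\rho-\kappa_0\gamma$. Let $A$ be the local ring of $R$ at the point $(\kappa_0,\Lambda_0)$.

\begin{theorem}\label{thm:families}
There are isomorphisms of $\W$-algebra modules over $A$:
\begin{enumerate}
\item $Y_{\cm}\otimes A\simeq\check Y_\lambda\otimes A$ if $\kappa_0\notin\Q_{<0}$;
\item $Y_{\cm}\otimes A\simeq(\check X_\lambda)^\vee\otimes A$ if $\kappa_0\notin\Q_{>0}$.
\end{enumerate}
\end{theorem}

Restricting to the line $\Lambda=\lambda+\rho-\kappa\gamma$ will give Theorem \ref{intro:main}, which we restate.

\begin{theorem}\label{thm:main}
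The module $T^{\kappa_0}_{\lambda,\cm}$ is isomorphic to $\check T^{1/\kappa_0}_{\cm,\lambda}$ if $\kappa_0\notin\Q_{<0}$, and to $(\check T^{1/\kappa_0}_{\cm,\lambda})^\vee$ if $\kappa_0\notin\Q_{>0}$.
\end{theorem}

\section{Proof of Theorems \ref{thm:families} and \ref{thm:main}}\label{sec:proof}
We first realise all families as lattices in $F_\K=F\otimes_R\K$, where $\K$ is the fraction field of $R$.

Let $v$ be the highest weight vector of $F$. Consider the multisets of pairs $(i,n)$, with $1\leq i\leq r$ and $n\geq1$, such that the sum of the $n$'s is $d$. There are $P(d)$ of them. For each one, choose an order and form the vector $\prod W^i_{-n}\,v\in F_d$. Let $M_d$ be the $R$-span of these vectors, and let $D_d(\Lambda)$ be the determinant of their coordinates in the monomial basis of $F_d$.

By (F1), the operator $W^i_{-n}$ is a polynomial of degree $d_i-1$ in $\Lambda$. Its leading term is the $(-n)$-th Heisenberg mode of the gradient of $I_i$ at $\Lambda$. The Jacobian of $I_1,\dots,I_r$ is a non-zero multiple of $\prod_{\alpha\in\Delta^+}(\Lambda,\alpha)$. Each index $i$ occurs
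\[
e_d=\sum_{m,n\geq1}P(d-mn)
\]
times in total among our multisets. Therefore, the leading term of $D_d$ in $\Lambda$ is a non-zero constant times
\begin{equation}\label{eq:leading}
\prod_{\alpha\in\Delta^+}(\Lambda,\alpha)^{e_d}.
\end{equation}

In particular, $M=\bigoplus_dM_d$ is free and $v$ generates $F_\K$. By \eqref{eq:Fockdual}, the dual $F_\K^\vee$ is generated by its top as well. So $F_\K$ is irreducible.

For a family $Z$, the module $Z\otimes\K$ has the highest weight and the graded dimension of $F_\K$, hence is isomorphic to it. We regard $Z$ as a lattice in $F_\K$, normalised by $Z_0=Rv$. For the families of \S\S\ref{sec:Wak}--\ref{sec:duality}, this embedding is the natural map to $F$.

The isomorphism $F_\K\simeq F_\K^\vee$ defines a bilinear form $B$ with $B(v,v)=1$. It is symmetric by uniqueness, and $Z^\vee$ is the lattice dual to $Z$. Let $N$ be the lattice dual to $M$. Every family contains $M$, and so does its dual. Thus
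\begin{equation}\label{eq:sandwich}
M\subset Z\subset N.
\end{equation}

The following is the Kac determinant formula for $\W$-algebras, see \cite{Wat89,BS93}. We include a proof, since we need it for all $\g$ and over $R$.

\begin{lemma}\label{lem:Kac}
Up to a unit, the Gram determinant $G_d$ of $B$ on $M_d$ equals
\[
\prod_{\alpha\in\Delta}\ \prod_{m,n\geq1}f_{\alpha,m,n}^{\,P(d-mn)}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Fockdual}, we have $G_d=D_d(\Lambda)D_d(w_0\Lambda)$ up to a unit. The entries of the Gram matrix depend only on the highest weight. So $G_d$ is $W$-invariant by (F3).

Let $\alpha$ be simple. Then $(\alpha,\crho)=1$, so Proposition \ref{prop:reduced} for $\cm=0$ applies to all $m,n\geq1$. Since $M\subset X_0\subset F$, it shows that $f_{\alpha,m,n}^{P(d-mn)}$ divides $D_d$, hence $G_d$. By $W$-invariance, this power divides $G_d$ for every $\alpha\in\Delta$.

The elements $f_{\alpha,m,n}$ with $\alpha\in\Delta$ and $m,n\geq1$ are pairwise non-associate. So the whole product divides $G_d$. By \eqref{eq:leading}, the two have the same leading term in $\Lambda$ up to a unit.
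\end{proof}

We can now locate each family in codimension one. For $\alpha\in\Delta$, put
\[
a=(\lambda+\rho,\alpha^\vee),\qquad b=(\alpha,\gamma).
\]
These are non-zero integers with the sign of $\alpha$.

\begin{lemma}\label{lem:codim}
Let $\p\subset R$ be a prime ideal of height one. All equalities below are understood after localisation at $\p$.
\begin{enumerate}
\item If $\p$ is not of the form $(f_{\alpha,m,n})$ with $m,n\geq1$, then every family equals $M=N$.
\item If $\p=(f_{\alpha,m,n})$ with $m,n\geq1$ and $\alpha<0$, then $X_{\cm}$, $Y_{\cm}$, $\check X_\lambda$ and $\check Y_\lambda$ equal $F$.
\item If $\p=(f_{\alpha,m,n})$ with $m,n\geq1$ and $\alpha>0$, then
\[
X_{\cm}=\begin{cases}M&(n\geq b)\\F&(n<b),\end{cases}\qquad
Y_{\cm}=\begin{cases}M&(n>b)\\F&(n\leq b),\end{cases}
\]
\[
\check X_\lambda=\begin{cases}M&(m\geq a)\\F&(m<a),\end{cases}\qquad
\check Y_\lambda=\begin{cases}M&(m>a)\\F&(m\leq a).\end{cases}
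\]
Moreover, $F=N$ if $n\geq b$ or $m\geq a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) follows from \eqref{eq:sandwich} and Lemma \ref{lem:Kac}. Apply Proposition \ref{prop:reduced} to $\g$ and, using \eqref{eq:fdual}, to $\check\g$. This gives (2), and the cases of (3) in which the family equals $F$.

In the remaining cases, the family $Z$ satisfies $M\subset Z\subset F\subset N$, and $F_d/Z_d$ has length $P(d-mn)$ at $\p$. By Lemma \ref{lem:Kac}, this is the whole length of $N_d/M_d$. Hence $Z=M$ and $F=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
The ring $A$ is normal, so a free $A$-lattice is the intersection of its localisations at the primes of height one. It therefore suffices to compare the lattices at those primes of height one which pass through $(\kappa_0,\Lambda_0)$.

By Lemma \ref{lem:codim} (1), we may assume that $\p=(f_{\alpha,m,n})$ with $m,n\geq1$. The condition that $f_{\alpha,m,n}$ vanishes at $(\kappa_0,\Lambda_0)$ reads
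\begin{equation}\label{eq:key}
c_\alpha(m-a)=\kappa_0(n-b).
\end{equation}

(1) Let $\kappa_0\notin\Q_{<0}$. If $\alpha<0$, both lattices equal $F$ at $\p$. If $\alpha>0$, then \eqref{eq:key} shows that $n>b$ if and only if $m>a$. By Lemma \ref{lem:codim} (3), $Y_{\cm}$ and $\check Y_\lambda$ are either both $M$ or both $F$ at $\p$.

(2) Let $\kappa_0\notin\Q_{>0}$. If $\alpha<0$, then $m-a$ and $n-b$ are both positive, which contradicts \eqref{eq:key}. So $\alpha>0$, and \eqref{eq:key} shows that $n>b$ if and only if $m<a$. By Lemma \ref{lem:codim} (3), there are two possibilities at $\p$:
\begin{itemize}
\item $n>b$ and $m<a$, in which case $Y_{\cm}=M$ and $\check X_\lambda=F=N$;
\item $n\leq b$ and $m\geq a$, in which case $Y_{\cm}=F=N$ and $\check X_\lambda=M$.
\end{itemize}
In both cases, the two lattices are dual to each other.
\end{proof}

In both cases of part (2) we found $F=N$ at $\p$. Hence
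\begin{equation}\label{eq:FN}
F\otimes A=N\otimes A\qquad(\kappa_0\notin\Q_{>0}).
\end{equation}

By Lemma \ref{lem:vanish}, the maps $M_\lambda\twoheadrightarrow L_\lambda\hookrightarrow M_\lambda^*$ induce
\begin{equation}\label{eq:XTY}
X_{\cm}|_{\nu=\lambda}\twoheadrightarrow T^\kappa_{\lambda,\cm}\hookrightarrow Y_{\cm}|_{\nu=\lambda}.
\end{equation}
This holds over $\C[\kappa^{\pm1}]$ and at each level. The kernel of the first map and the cokernel of the second are free. We first recover a result of \cite{AF19}.

\begin{lemma}\label{lem:irr}
If $\kappa_0\notin\Q$, then $T^{\kappa_0}_{\lambda,\cm}$ is irreducible.
\end{lemma}
\begin{proof}
Equation \eqref{eq:key} forces $m=a$ and $n=b$, so that $\alpha>0$. By Lemma \ref{lem:codim}, we have $X_{\cm}\otimes A=M\otimes A$ and $Y_{\cm}\otimes A=N\otimes A$.

Thus the fibre of $X_{\cm}$ is generated by its top. The fibre of $Y_{\cm}$ is its dual, so each of its non-zero submodules contains the top. By \eqref{eq:XTY}, the module $T^{\kappa_0}_{\lambda,\cm}$ has both properties.
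\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal{O}$ be the local ring of $\C[\kappa]$ at $\kappa_0$. We restrict all families along the map $A\to\mathcal{O}$ given by $\Lambda=\lambda+\rho-\kappa\gamma$. On this line, $\nu=\lambda$. Also $\check\Lambda=\cm+\crho-(\lambda+\rho)/\kappa$, so the universal weight for $\check\g$ is $\cm$.

By \eqref{eq:XTY} and its analogue for $\check\g$, we have embeddings over $\mathcal{O}$ with free quotients:
\[
T^\kappa_{\lambda,\cm}\subset Y_{\cm}\otimes\mathcal{O},\qquad
\check T^{1/\kappa}_{\cm,\lambda}\subset\check Y_\lambda\otimes\mathcal{O},\qquad
(\check T^{1/\kappa}_{\cm,\lambda})^\vee\subset(\check X_\lambda)^\vee\otimes\mathcal{O}.
\]
The three submodules are defined over $\C[\kappa^{\pm1}]$ and have free graded pieces. By Lemma \ref{lem:irr}, they are generated by their tops at any irrational level. The same is then true over $\C(\kappa)$.

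Consequently, each submodule is the intersection of the ambient $\mathcal{O}$-module with the submodule generated over $\C(\kappa)$ by the top. The isomorphisms of Theorem \ref{thm:families} preserve the tops, so they restrict to isomorphisms between these submodules. Specialising to $\kappa=\kappa_0$ gives the assertion.
\end{proof}

\section{Free fields and negative levels}\label{sec:free}
In this section, $\kappa\in\C^\times$ is a fixed number and $\Lambda_0=\lambda+\rho-\kappa\gamma$. Let $\WW_\lambda$ be the Wakimoto module of highest weight $\lambda$. The map $\mathbb{V}^\kappa_\lambda\to\WW_\lambda$ induces a homomorphism
\begin{equation}\label{eq:Miura}
T^\kappa_{\lambda,\cm}\longrightarrow F(\Lambda_0).
\end{equation}
Its target is the Fock module of highest weight $\lambda-\kappa\cm$.

\begin{proof}[Proof of Theorem \ref{intro:Fock}]
We show that \eqref{eq:Miura} is injective. The complex $C_-(L_\lambda)$ has no terms in negative cohomological degree. So $T^\kappa_{\lambda,\cm}$ is the kernel of $d$ on
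\[
C^0=U(t^{-1}\bo^-[t^{-1}])\otimes L_\lambda.
\]
Let $K$ be the kernel of $\dst$ on $C^0$. We claim that $K$ is concentrated in $\h$-weight $\lambda$.

First, the PBW symbol of a non-zero element of $K$ is a non-zero polynomial map $\bo[\![t]\!]\to L_\lambda$. It is equivariant for the adjoint action of the group $\exp\n[\![t]\!]$. Every element of $\bo[\![t]\!]$ whose constant term has regular $\h$-component is conjugate under this group to an element of $\h[\![t]\!]$. Such elements are dense, so the restriction of the symbol to $\h[\![t]\!]$ is non-zero. Hence every $\h$-weight of $K$ is a weight of $L_\lambda$. This proves the claim for $\lambda=0$.

Next, the currents $\widehat h(z)$ ($h\in\h$) make $K$ a direct sum of Fock modules over $\pi^\kappa$. In $\dst$-cohomology, the sum of the Sugawara and ghost conformal vectors equals the standard conformal vector of $\pi^\kappa$ minus $\partial\widehat\rho/\kappa$. Indeed, this identity holds in the Wakimoto realisation \cite{FF90,Fre07}, and the case $\lambda=0$ of the claim shows that it can be checked there.

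A Fock highest weight vector in $K$, of weight $\xi$ and depth $j$, therefore satisfies
\[
|\xi+\rho|^2-|\lambda+\rho|^2=2\kappa j.
\]
As $\xi$ is a weight of $L_\lambda$, the left-hand side is a rational number, which is negative unless $\xi=\lambda$. For $\kappa\notin\Q_{<0}$, this forces $\xi=\lambda$. The claim follows.

Now let $y\neq0$ lie in $T^\kappa_{\lambda,\cm}$. Since $d_{\cm}$ lowers heights, the component of $y$ of maximal height lies in $K$. By the claim, it is a non-zero element $y_\lambda$ of the Fock module generated by the highest weight vector. By (W3), its image in the $\dst$-cohomology of $\WW_\lambda$ is non-zero.

Suppose that the image of $y$ in the complex of $\WW_\lambda$ is $dz$. If the top component of $z$ has greater height than $\lambda$, it is $\dst$-closed, hence $\dst$-exact by (W3). We can then lower its height by subtracting a $d$-coboundary from $z$. After finitely many steps, $z$ has no component of greater height than $\lambda$. The component of weight $\lambda$ of $dz$ then shows that the image of $y_\lambda$ is $\dst$-exact, a contradiction.
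\end{proof}

\begin{remark}
This gives a second proof of Theorem \ref{intro:main} (1). By Theorem \ref{intro:Fock}, both modules embed into $F(\Lambda_0)$. Each is then the limit of the irreducible submodules generated by the top at irrational levels.
\end{remark}

\begin{proof}[Proof of Corollary \ref{intro:negative}]
(1) Take $\cm=0$. Theorem \ref{intro:Fock} for $\check\g$, with trivial highest weight, embeds $\check T^{1/\kappa}_{0,\lambda}$ into $F(\Lambda_0)$. By Theorem \ref{thm:main}, the module $T^\kappa_{\lambda,0}$ is therefore a quotient of $F(\Lambda_0)^\vee$. By \eqref{eq:FN}, the latter is the fibre of $M$, so it is generated by its top.

Again by Theorem \ref{thm:main}, the isomorphism \eqref{eq:conj} holds if and only if $T^\kappa_{\lambda,0}$ is isomorphic to its dual. For a module generated by its highest weight vector, this is equivalent to irreducibility.

(2) By assumption, there is a simple root $\alpha$ with $-\kappa/c_\alpha\neq1$. Write $-\kappa/c_\alpha=p/q$ with positive integers $p,q$. Passing to $\check\g$ and $1/\kappa$ inverts this ratio, so we may assume that $p>q$.

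Take $\lambda=p\rho$ and $\cm=0$. By \eqref{eq:char} and the Weyl character formula, $T^\kappa_{\lambda,0}$ has dimension $P(d)$ in each degree $d\leq p$. In particular, this holds for $d=q+1$.

On the other hand, $a=p+1$ and $b=1$, so $(m,n)=(1,q+1)$ satisfies \eqref{eq:key}. By Proposition \ref{prop:reduced}, the determinant of $X_0\to F$ in degree $q+1$ vanishes at $(\kappa,\Lambda_0)$. By \eqref{eq:XTY}, the map \eqref{eq:Miura} is then not surjective in this degree, hence not injective. As it is non-zero, $T^\kappa_{\lambda,0}$ is reducible. We conclude by (1).
\end{proof}

For example, take $\g=\mathfrak{sl}_2$, $\kappa=-2$ and $\lambda=\alpha_1$. Then $T^\kappa_{\lambda,0}$ is the Virasoro Verma module of central charge $28$ and conformal weight $-2$, divided by the submodule generated by its singular vector of degree $3$. It still has a singular vector of degree $2$. So it is not isomorphic to its contragredient, which is $\check T^{1/\kappa}_{0,\lambda}$.

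\end{document}
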